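\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\R{\mathbb{R}}
\def\Sph{\mathbb{S}}
\def\eps{\varepsilon}
\def\KGa{\mathcal{K}(\gamma)}
\def\sep{\operatorname{sep}}
\def\tr{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Cones in the Alt-Phillips problem and spherical codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the minimizing cones of the Alt-Phillips problem in the limit $\gamma\to2$.

The cones concentrate on a subset of the sphere. This set is either a spherical code in equilibrium, or it carries a stationary generalized varifold. Conversely, every jammed spherical code arises in this way, as does an optimal code with any prescribed number of points. As a consequence, the number of cones in $\R^d$ is at least $(2-\gamma)^{-(d-1)/2}$, up to a logarithmic factor. We also show that, in high dimensions, non-radial positive cones exist as soon as $2-\gamma\le 3/(5\log d)$.
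\end{abstract}
\maketitle

\section{Introduction}

Let $\gamma\in[0,2)$ and $d\ge2$. The \textit{Alt-Phillips problem} \cite{P,AP} concerns non-negative minimizers of
\begin{equation}
\label{EqnAP}
\mathcal{E}_\gamma(u;\Omega):=\int_\Omega\frac{|Du|^2}{2}+u^\gamma\chi_{\{u>0\}},\qquad\Omega\subset\R^d.
\end{equation}
By the monotonicity formula of Weiss \cite{W}, blow-ups at free boundary points are homogeneous of degree
$$
\beta:=\frac{2}{2-\gamma}.
$$
Non-trivial homogeneous minimizers are called \textit{minimizing cones}. Regular points are modeled on the \textit{flat cone}
\begin{equation}
\label{EqnFlat}
c_\gamma[(x\cdot e)_+]^\beta,\qquad |e|=1,\quad c_\gamma^{2-\gamma}=(2-\gamma)^2/2.
\end{equation}
All other cones model singularities, and a basic problem is to find out what they look like.

The answer is known for the obstacle problem, $\gamma=1$, where singular cones are quadratic polynomials \cite{C}. Savin and Yu \cite{SY2} proved that, as $\gamma\to1$, cones concentrate around those polynomials that are radial in a subspace. For $\gamma<1$, see \cite{SY1,CT} for examples and \cite{F} for a flatness theorem.

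For $\gamma\in(1,2)$ the energy is convex, so every homogeneous solution is a minimizing cone. In the plane these cones were classified by ODE methods, and there are about $\sqrt{2\beta}$ of them \cite{BBLT}. In higher dimensions, Carducci and Tortone \cite{CT} found local branches bifurcating from the radial cone at a sequence of exponents, the first of which is $2-\gamma=4/(d+7)$. To our knowledge, there is no description of general cones for $d\ge3$ when $\gamma$ is far from $1$.

\medskip

In this paper we study the other end of the convex range, $\gamma\to2$. The symmetry found in \cite{SY2} is lost there, and the cones are governed by the packing of caps on the sphere $\Sph:=\partial B_1$.

To a cone $u$ we attach its \textit{transformed cone} and its \textit{density},
\begin{equation}
\label{EqnTransformed}
w:=(u/c_\gamma)^{1/\beta},\qquad
\Theta(w):=\int_\Sph w^{2\beta-2}\Big/\int_\Sph[(x_1)_+]^{2\beta-2}.
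\end{equation}
The number $\Theta$ is the Weiss energy of $u$ divided by that of the flat cone. For a compact set $E\subset\Sph$, we write
$$
h_E(x):=\max_{e\in E}x\cdot e.
$$

A \textit{code} is a finite set $E=\{e_1,\dots,e_N\}\subset\Sph$ with $N\ge2$. Its \textit{separation} $\sep(E)$ is the least angle between two of its points, and pairs that attain this angle are \textit{contacts}. The code is \textit{balanced} if there are weights $\omega_{ij}=\omega_{ji}\ge0$, supported on the contacts and not all zero, such that
$$
\sum_j\omega_{ij}e_j\ \text{ is parallel to }e_i\ \text{ for every }i.
$$
This is the criticality condition for the function $\sep$; see \cite{BBK}.

A \textit{stationary stress} is a finite non-zero measure $S$ on $\Sph$, with values in non-negative symmetric $2$-tensors, such that $\int S:\nabla X=0$ for all smooth tangent vector fields $X$. Minimal submanifolds and stationary varifolds give examples. In general, $S$ is a stationary generalized varifold in the spirit of \cite{AS}.

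Our \textbf{main results} are the following two theorems.

\begin{thm}
\label{ThmLimit}
Let $w_n$ be the transformed cones of non-flat minimizing cones in $\R^d$ with exponents $\gamma_n\to2$. Along a subsequence,
$$
w_n\to h_E\ \text{ locally uniformly in }\R^d,
$$
where $E\subset\Sph$ is compact and lies in no open hemisphere. Moreover, one of the following holds:
\begin{enumerate}
\item $E$ is a balanced code;
\item $E$ is infinite and contains the support of a stationary stress. In particular, $E$ has a connected subset that lies in no open hemisphere.
\end{enumerate}
If $\Theta(w_n)$ is bounded, then the first alternative holds.
\end{thm}

A code is \textit{optimal} if it maximizes $\sep$ among codes with $N$ points. It is \textit{jammed} if it is a strict local maximum of $\sep$ modulo rotations; see \cite{CJKT}.

\begin{thm}
\label{ThmCodes}
Let $N\ge3$.
\begin{enumerate}
\item If $E$ is a jammed code with $N$ points, then for all $\gamma$ close to $2$ there are minimizing cones with $w_\gamma\to h_E$ and $\Theta(w_\gamma)\to N$ as $\gamma\to2$.
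\item For all $\gamma$ close to $2$ there are minimizing cones with $\Theta(w_\gamma)\to N$, such that every limit of $w_\gamma$ is $h_E$ for an optimal code $E$ with $N$ points.
\end{enumerate}
\end{thm}

No symmetry is assumed in Theorem \ref{ThmCodes}. In particular, a classification of the limiting profiles would contain a solution of the Tammes problem for every $N$ and $d$.

The next result quantifies the loss of symmetry.

\begin{thm}
\label{ThmMany}
\leavevmode
\begin{enumerate}
\item There is $c=c(d)>0$ with the following property. If $\beta\ge1/c$, then for each integer
$$
3\le N\le c\,(\beta/\log\beta)^{\frac{d-1}{2}}
$$
there is a minimizing cone in $\R^d$ with $|\Theta-N|\le1/\beta$.
\item If $d$ is sufficiently large and $0<2-\gamma\le\frac{3}{5\log d}$, then there is a minimizing cone that is positive in $\R^d\setminus\{0\}$ and not radial.
\end{enumerate}
\end{thm}

In the plane, the resulting count of cones is sharp up to the logarithm by \cite{BBLT}. The range in (2) begins long before the first bifurcation from the radial cone.

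\begin{rem}
Curved minimal submanifolds do occur in the second alternative of Theorem \ref{ThmLimit}; see Corollary \ref{CorVeronese}. For comparison, free boundaries converge to minimal hypersurfaces in the opposite limit $\gamma\to-2$ \cite{DS}.
\end{rem}

\begin{rem}
We do not classify the cones for a fixed $\gamma$. We also do not decide exactly which sets $E$ are limits. For codes, being balanced is necessary and being jammed is sufficient, and a gap remains between these conditions.
\end{rem}

Theorem \ref{ThmLimit} rests on a conservation law that holds for every $\gamma\in(1,2)$, and whose density has a sign. Below, $I$ is the metric on $\Sph$, and $D^2w$ is restricted to the tangent spaces of $\Sph$.

\begin{lem}
\label{LemTensor}
Let $w$ be the transformed cone of a minimizing cone with $\gamma\in(1,2)$. Then the tensor
\begin{equation}
\label{EqnS}
S:=w^{2\beta-1}\Big(D^2w+\frac{\Delta w}{2\beta-2}\,I\Big)\chi_{\{w>0\}}
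\end{equation}
is non-negative and divergence free on $\Sph$. More precisely, $\int_\Sph S:\nabla X=0$ for every bounded tangent field $X$ that is smooth in $\{w>0\}$ and satisfies $|\nabla X|\le C/w$.
\end{lem}

When $d=2$, the lemma says that $w^{2\beta-1}(w''+w)$ is constant. This is the first integral of the planar problem. It is also the equation of the self-similar curves classified by Andrews \cite{An}.

The proof of Theorem \ref{ThmCodes} follows the scheme of Gui and Wei \cite{GW}, who related multi-peak solutions of singularly perturbed equations to sphere packing. The count in Theorem \ref{ThmMany}(1) is modeled on Lin, Ni and Wei \cite{LNW}. Our nonlinearity is not Lipschitz at $0$, so we perform the finite-dimensional reduction by convex minimization, as in Amann \cite{Am}.

\medskip

The paper is \textbf{organized as follows}. Section \ref{SecPrelim} contains preliminaries. We prove Lemma \ref{LemTensor} in Section \ref{SecTensor}, and Theorem \ref{ThmLimit} in Section \ref{SecLimit}. In Section \ref{SecCodes} we prove Theorem \ref{ThmCodes} and Theorem \ref{ThmMany}(1). Section \ref{SecGroup} treats cones that are invariant under a group, and gives Theorem \ref{ThmMany}(2).

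\section{Preliminaries}
\label{SecPrelim}

From now on $\gamma\in(1,2)$, that is, $\beta>2$. We write $D$ and $\Delta$ for derivatives in $\R^d$, and $\nabla$ and $\Delta_\Sph$ for derivatives on $\Sph$. Integrals and norms are taken on $\Sph$ unless stated otherwise.

\subsection{The Alt-Phillips functional}

Since $\mathcal{E}_\gamma$ is convex, minimizing cones are exactly the non-trivial, non-negative, $\beta$-homogeneous solutions of $\Delta u=\gamma u^{\gamma-1}$. They are $C^2$ in $\R^d$ and smooth where positive. We use one result from the literature.

\begin{prop}[\cite{AP,B,WY}; see also {\cite[Proposition 2.2]{SY2}}]
\label{PropConvex}
A minimizing cone $u$ with $\gamma\in(1,2)$ is convex. Either $u$ is flat, or $\{u=0\}$ has measure zero.
\end{prop}

The function $v=u/c_\gamma$ solves $\Delta v=f(v)$, where
$$
f(t):=\beta(\beta-1)|t|^{-2/\beta}t.
$$
On the sphere, this equation reads
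\begin{equation}
\label{EqnSphere}
Lv+f(v)=0,\qquad L:=-\Delta_\Sph-\lambda,\qquad\lambda:=\beta(\beta+d-2).
\end{equation}
Conversely, each non-trivial solution $v\ge0$ of \eqref{EqnSphere} extends to a cone. Solutions of \eqref{EqnSphere} are the critical points of the $C^1$ functional
$$
J(v):=\frac12\int|\nabla v|^2-\lambda v^2+\beta^2|v|^\gamma,\qquad v\in H^1(\Sph).
$$
Testing \eqref{EqnSphere} with $v$ gives
\begin{equation}
\label{EqnEnergy}
J(v)=\frac\beta2\int v^\gamma=\frac{\beta\mu}{2}\,\Theta,\qquad\mu:=\int[(x_1)_+]^{2\beta-2}.
\end{equation}
The number $\mu$ is comparable to $\beta^{-(d-1)/2}$, with constants depending on $d$.

\subsection{The transformed cone}

Let $\KGa$ denote the class of transformed cones $w=v^{1/\beta}$ from \eqref{EqnTransformed}.

\begin{prop}
\label{PropW}
Each $w\in\KGa$ is convex, $1$-homogeneous and $1$-Lipschitz. In $\{w>0\}$ we have
\begin{equation}
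\label{EqnW}
w\Delta w=(\beta-1)(1-|Dw|^2)\qquad\text{and}\qquad0\le D^2w\le\beta/w.
\end{equation}
If $w(x)\ge\sigma>0$ and $\beta\ge4/\sigma$, then $|D^3w(x)|\le C(d,\sigma)\beta^2$.
\end{prop}

\begin{proof}
The function $w$ is the gauge of the convex set $\{v\le1\}$, so it is convex. The equation in \eqref{EqnW} is a rewriting of $\Delta v=f(v)$. Together with $D^2w\ge0$, it gives $|Dw|\le1$ and the bound on $D^2w$.

For the last claim, set $W(y)=\beta[w(x+y/\beta)-w(x)]$. This function is bounded in $C^{1,1}(B_2)$ and solves
$$
\Delta W=(1-1/\beta)\,\frac{1-|DW|^2}{w(x)+W/\beta}.
$$
Two applications of the Schauder estimates bound $D^3W(0)$.
\end{proof}

\subsection{Codes and stresses}

\begin{lem}
\label{LemGordan}
If a code $\{e_1,\dots,e_N\}$ is not balanced, then there are skew-symmetric matrices $\Lambda_1,\dots,\Lambda_N$ such that
$$
(e_i-e_j)\cdot(\Lambda_i-\Lambda_j)(e_i+e_j)>0\quad\text{for every contact }\{e_i,e_j\}.
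$$
\end{lem}

\begin{proof}
For each contact, consider the linear form $\xi_i\cdot e_j+\xi_j\cdot e_i$ in the variables $\xi_k\in e_k^\perp$. Since the code is not balanced, no non-trivial combination of these forms with non-negative coefficients vanishes. By separation of convex sets, there is $\xi$ at which all of them are negative.

Choose skew-symmetric $\Lambda_i$ with $\Lambda_ie_i=\xi_i$. The expression in the lemma then equals $-2(\xi_i\cdot e_j+\xi_j\cdot e_i)$.
\end{proof}

\begin{lem}
\label{LemHemisphere}
No connected component of the support of a stationary stress $S$ lies in an open hemisphere.
\end{lem}

\begin{proof}
Suppose that a component lies in $\{x\cdot a>0\}$. Then so does some non-empty subset $F$ of the support that is relatively open and closed. Take $X=\nabla(x\cdot a)$ near $F$, and $X=0$ near the rest of the support. Since $\nabla X=-(x\cdot a)I$ near $F$, we get $\int_F(x\cdot a)\,d(\tr S)=0$. This is impossible.
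\end{proof}

\section{A divergence-free tensor}
\label{SecTensor}

\begin{proof}[Proof of Lemma \ref{LemTensor}]
The sign of $S$ follows from the convexity of $w$.

Put $s=\beta-1$. On $\Sph\cap\{w>0\}$, the restriction of $D^2w$ is $A=\nabla^2w+wI$. Its trace is $H:=\Delta w$, and $|Dw|^2=w^2+|\nabla w|^2$. Commuting derivatives on the sphere gives $\operatorname{div}A=\nabla H$, and direct differentiation gives $\nabla|Dw|^2=2A\nabla w$. Differentiating \eqref{EqnW}, we obtain
\begin{equation}
\label{EqnDiff}
2sA\nabla w+w\nabla H+H\nabla w=0.
\end{equation}
On the other hand,
\begin{align*}
\operatorname{div}S&=w^{2s}\Big[(2s+1)A\nabla w+w\nabla H+\frac{(2s+1)H\nabla w+w\nabla H}{2s}\Big]\\
&=\frac{2s+1}{2s}\,w^{2s}\big[2sA\nabla w+w\nabla H+H\nabla w\big].
\end{align*}
By \eqref{EqnDiff}, this vanishes in $\{w>0\}$.

It remains to handle the zero set. From \eqref{EqnW} we have
\begin{equation}
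\label{EqnSBound}
|S|\le C_d\,\beta\,w^{2\beta-2}.
\end{equation}
Multiply $X$ by a cutoff $\varphi(w/\eta)$, where $\varphi=0$ on $[0,1]$ and $\varphi=1$ on $[2,\infty)$, and integrate by parts. The term containing $\varphi'$ is $O(\eta^{2\beta-3})$, which vanishes as $\eta\to0$.
\end{proof}

\section{Concentration around balanced sets}
\label{SecLimit}

In this section, $w_n\in\mathcal{K}(\gamma_n)$ are not flat and $\gamma_n\to2$. We often omit the index $n$ from $w_n$, $\beta_n$ and $S_n$.

By Proposition \ref{PropW}, a subsequence converges locally uniformly to a function $h\ge0$ that is convex, $1$-homogeneous and $1$-Lipschitz. We define
$$
E:=\{e\in\Sph:\ h(e)=1\}.
$$
By convexity, if $x_n\to x$, then every limit of $Dw_n(x_n)$ is a subgradient of $h$ at $x$. A subgradient $p$ at $e\in E$ satisfies $p\cdot e=1$ and $|p|\le1$. Hence
\begin{equation}
\label{EqnGradientOnE}
Dh(e)=e\quad\text{and}\quad h(x)\ge x\cdot e\qquad\text{for }e\in E,\ x\in\R^d.
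\end{equation}

\begin{lem}
\label{LemShape}
The set $E$ meets every closed hemisphere, and $h=h_E$.
\end{lem}

\begin{proof}
Let $v=w^\beta$. By Proposition \ref{PropConvex}, almost every $a\in\Sph$ satisfies $w_n(-a)>0$ for all $n$. For such $a$, the derivative $v_a=a\cdot Dv$ is negative at $-a$. Let $z_n$ be its minimum point on $\Sph$. Then $w(z_n)>0$, and near $z_n$ we have
$$
\Delta_\Sph v_a+(\beta-1)(\beta+d-3)v_a=(\beta-1)(\beta-2)w^{-2}v_a.
$$
It follows that $w(z_n)^2\ge(\beta-2)/(\beta+d-3)$. So any limit $z$ of $z_n$ belongs to $E$. Since $a\cdot Dw(z_n)<0$, \eqref{EqnGradientOnE} gives $a\cdot z\le0$. By compactness, such a point $z\in E$ exists for every $a\in\Sph$. This proves the first claim, and shows that $h_E\ge0$.

The measures $\Delta w_n$ are locally bounded. By \eqref{EqnW}, we have $|Dw_n|\to1$ in $L^1_{loc}(\{h>0\})$. Thus $p=Dh(x)$ is a unit vector for almost every $x\in\{h>0\}$. Since $h(p)\ge p\cdot p=1$, we have $p\in E$, and $h(x)=x\cdot p\le h_E(x)$. Therefore $h\le h_E$. The opposite inequality is contained in \eqref{EqnGradientOnE}.
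\end{proof}

Each point of $E$ carries a definite amount of density:

\begin{lem}
\label{LemPeak}
Let $e\in E$ and $r>0$. For all large $n$ there is $z_n\in\Sph\cap B_r(e)$ such that
$$
w_n^{2\beta-2}\ge c_d>0\quad\text{on }\Sph\cap B_{\beta^{-1/2}}(z_n).
$$
\end{lem}

\begin{proof}
Let $\rho=1-w^2\ge0$ on $\Sph$. We first find $z\in\Sph\cap B_r(e)$ with $\rho(z)\le2d/(\beta-1)$. We may assume that $\rho>0$ in $B_r(e)$.

Fix a smooth $\varphi:\Sph\to[0,1]$, compactly supported in $B_r(e)$, with $\varphi(e)=1$. Let $k$ be the minimum of $\rho/\varphi^2$, attained at $z$. Then $\rho(z)\le k\le\rho(e)\to0$. At $z$ we have $\nabla\rho=k\nabla(\varphi^2)$ and $\Delta_\Sph\rho\ge k\Delta_\Sph(\varphi^2)$. For large $n$, this gives
$$
|\nabla w|^2=k\rho|\nabla\varphi|^2/w^2\le\rho/2\quad\text{and}\quad w\Delta_\Sph w\le1\quad\text{at }z.
$$
By \eqref{EqnW}, we conclude that $(\beta-1)\rho(z)/2\le w\Delta_\Sph w+(d-1)w^2\le d$.

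Now $|\nabla w(z)|^2\le\rho(z)\le C_d/\beta$. For $x\in\Sph\cap B_{\beta^{-1/2}}(z)$, convexity gives
$$
w(x)\ge Dw(z)\cdot x\ge w(z)\,z\cdot x-|\nabla w(z)||x-z|\ge1-C_d/\beta.\qedhere
$$
\end{proof}

We now treat the two alternatives, starting with the second.

\begin{lem}
\label{LemInfinite}
If $E$ is infinite, then it contains the support of a stationary stress.
\end{lem}

\begin{proof}
Let $e$ be an accumulation point of $E$, and let $\eta>0$ be small. By \eqref{EqnGradientOnE}, the convex function $h$ is not affine in $B_\eta(e)$. So the measure $\Delta h$ has positive mass there. By weak convergence and homogeneity, $\int_{\Sph\cap B_{2\eta}(e)}\Delta w_n\ge c_\eta>0$ for large $n$. Since $w_n\ge1-3\eta$ on this set,
$$
\int\tr S_n\ge c_\eta(1-3\eta)^{2\beta}.
$$
By \eqref{EqnSBound}, we have $|S_n|\le C\beta(1-\sigma/2)^{2\beta-2}$ on $\{h\le1-\sigma\}$ for large $n$. As $\eta$ and $\sigma$ are arbitrary, any weak limit of $S_n/\int\tr S_n$ is supported in $E$. Its trace has mass $1$, and it is stationary by Lemma \ref{LemTensor}.
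\end{proof}

\begin{lem}
\label{LemFinite}
If $E$ is finite, then it is a balanced code.
\end{lem}

\begin{proof}
By Lemma \ref{LemShape}, $E=\{e_1,\dots,e_N\}$ has at least two points. Let $\theta=\sep(E)$. An antipodal pair is balanced, so we assume $\theta<\pi$. Suppose that $E$ is not balanced, and take $\Lambda_i$ from Lemma \ref{LemGordan}.

\medskip
\textit{Step 1: The vector field.}

Call $e_i$ \textit{active} at $x$ if $h(x)=x\cdot e_i$. The subgradients of $h$ at $x$ form the convex hull of the active points.

If two points are active at $x\in\Sph$, then $h(x)\le\cos(\theta/2)$. Equality holds only if they form a contact and $x$ is their midpoint
$$
m_{ij}:=(e_i+e_j)/|e_i+e_j|.
$$
By the triangle inequality, only $e_i$ and $e_j$ are active at $m_{ij}$. Hence the segments $[e_i,e_j]$ of the contacts are edges of the convex hull of $E$, and they meet only at their endpoints.

Fix a smooth non-decreasing $\zeta:\R\to[0,1]$, with $\zeta(t)=0$ for $t\le-(1-\cos\theta)/2$ and $\zeta(t)=1$ for $t\ge(1-\cos\theta)/2$. We can then choose a smooth map $\Lambda$ from $\R^d$ to skew-symmetric matrices such that $\Lambda=\Lambda_i$ near each $e_i$, and
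$$
\Lambda(p)=\Lambda_j+\zeta\big(p\cdot(e_i-e_j)\big)(\Lambda_i-\Lambda_j)\quad\text{near }[e_i,e_j]
$$
for each contact with $i<j$. Define
$$
X(x):=\Lambda(Dw(x))\,x.
$$
This field is bounded and tangent to $\Sph$, and $|\nabla X|\le C\beta/w$. Lemma \ref{LemTensor} gives
\begin{equation}
\label{EqnZero}
\int S:\nabla X=0.
\end{equation}
Since $S$ is symmetric and $\Lambda$ is skew-symmetric, the integrand vanishes wherever $\Lambda$ is constant near $Dw(x)$.

\medskip
\textit{Step 2: The integrand near a midpoint.}

Fix a contact with $i<j$, and write $m=m_{ij}$ and $\nu=e_i-e_j$. Take $\eta>0$ so small that, on $\overline{B_{2\eta}(m)}$, the function $h$ is positive, only $e_i$ and $e_j$ can be active, and
$$
\nu\cdot(\Lambda_i-\Lambda_j)x\ge c>0.
$$
On this ball, the distance from $Dw$ to $[e_i,e_j]$ tends to $0$ uniformly.

For a unit vector $\tau\perp\nu$, the function $\tau\cdot Dw$ therefore converges uniformly to a constant. Its second derivatives are $O(\beta^2)$ by Proposition \ref{PropW}. By interpolation, $D^2w\,\tau=o(\beta)$ uniformly in $B_\eta(m)$. Computing the trace from \eqref{EqnW}, we obtain
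$$
D^2w=\beta\Big(a\,\frac{\nu\otimes\nu}{|\nu|^2}+o(1)\Big),\qquad a:=\frac{1-|Dw|^2}{w}.
$$
With $\zeta'=\zeta'(Dw\cdot\nu)$, it follows that
$$
S:\nabla X=\zeta'\,S\big(D^2w\,\nu,(\Lambda_i-\Lambda_j)x\big)
=\beta^2w^{2\beta-1}\zeta'\,\big[a^2\,\nu\cdot(\Lambda_i-\Lambda_j)x+o(1)\big].
$$
Where $\zeta'\ne0$, the point $Dw$ is close to the middle half of $[e_i,e_j]$, so $a$ is bounded below. For large $n$, we conclude that
\begin{equation}
\label{EqnPositive}
S:\nabla X\ge c\,\beta^2w^{2\beta-1}\zeta'\ge0\quad\text{on }\Sph\cap B_\eta(m).
\end{equation}
We use the same $\eta$ for all contacts, small enough that these balls are disjoint.

\medskip
\textit{Step 3: The remaining part of the sphere.}

We claim that there is $\sigma>0$ such that, for large $n$,
$$
w\le\cos(\theta/2)-\sigma
$$
at all points of $\Sph\setminus\bigcup B_\eta(m_{ij})$ where $S:\nabla X\neq0$.

Otherwise, such points accumulate at some $x$ with $h(x)\ge\cos(\theta/2)$ that is not a midpoint. By Step 1, a single $e_i$ is active at $x$. The gradients at these points converge to $e_i$, near which $\Lambda$ is constant. This is a contradiction.

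By \eqref{EqnSBound}, this region contributes at most $C\beta^2(\cos(\theta/2)-\sigma)^{2\beta-3}$ to \eqref{EqnZero} in absolute value.

\medskip
\textit{Step 4: Conclusion.}

Fix one contact, and let $\eta'=\min\{\eta,\sigma/4\}$. On $\Sph\cap B_{\eta'}(m)$, the function $\zeta(Dw\cdot\nu)$ converges almost everywhere to the indicator of $\{x\cdot\nu>0\}$. Its gradient is bounded by $C\beta\zeta'$. Lower semicontinuity of the total variation gives
$$
\int_{\Sph\cap B_{\eta'}(m)}\beta\zeta'\ge c>0\quad\text{for large }n.
$$
On this set, $w\ge\cos(\theta/2)-\sigma/2$. With \eqref{EqnPositive} and Step 3, we get
$$
\int S:\nabla X\ge c\beta\big(\cos(\theta/2)-\sigma/2\big)^{2\beta-1}-C\beta^2\big(\cos(\theta/2)-\sigma\big)^{2\beta-3}.
$$
The right-hand side is positive for large $n$, contradicting \eqref{EqnZero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmLimit}]
The convergence and the two alternatives follow from Lemmas \ref{LemShape}, \ref{LemInfinite}, \ref{LemFinite} and \ref{LemHemisphere}.

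If $E$ contains $k$ distinct points, then Lemma \ref{LemPeak} gives $\int w_n^{2\beta-2}\ge c_dk\beta^{-(d-1)/2}$ for large $n$. That is, $\liminf\Theta(w_n)\ge c_d'k$. So $E$ is finite when the densities are bounded.
\end{proof}

\section{Cones around spherical codes}
\label{SecCodes}

We regard $\sep$ as a continuous function of $\mathbf e=(e_1,\dots,e_N)\in\Sph^N$, where $N\ge3$. Note that $\sep\le2\pi/3$. We set
$$
\eps(\theta):=\cos^\beta(\theta/2),\qquad U_\xi(x):=[(x\cdot\xi)_+]^\beta\quad\text{for }\xi\in\R^d.
$$
The results of this section follow from one quantitative statement.

\begin{prop}
\label{PropExistence}
There is $M=M(d)\ge2$ with the following property. Let $\beta\ge M$ and $\theta_0>0$. Let $\mathcal U$ be a connected component of $\{\sep>\theta_0\}\subset\Sph^N$, and let $\theta_1=\max_{\mathcal U}\sep$. Suppose that
\begin{equation}
\label{EqnHypothesis}
\eps(\theta_0)\le\beta^{-M}\quad\text{and}\quad\eps(\theta_1)\le\beta^{-M}\eps(\theta_0).
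\end{equation}
Then there are $\mathbf e\in\mathcal U$ and $w\in\KGa$ such that
$$
\eps(\sep\mathbf e)+\Big\|w^\beta-\sum_iU_{e_i}\Big\|_{L^\infty}+|\Theta(w)-N|\le\beta^{M/2}\eps(\theta_1).
$$
\end{prop}

Until the end of its proof, we assume \eqref{EqnHypothesis} with $M$ large, and write $\eps_k=\eps(\theta_k)$. Constants $c$ and $C$ depend only on $d$, and not on $M$. Terms $o(1)$ tend to $0$ as $\beta\to\infty$, uniformly in all other parameters. From \eqref{EqnHypothesis} we have $\beta\theta_0^2\ge\log\beta$, and hence $N\le\beta^C$.

\subsection{Approximate solutions}

Our parameters range over the compact set
$$
\mathcal Y:=\{\xi=(r_1e_1,\dots,r_Ne_N):\ \mathbf e\in\overline{\mathcal U},\ |r_i-1|\le\eps_0\}\subset\R^{Nd}.
$$
For $\xi\in\mathcal Y$, put
$$
U_i:=U_{r_ie_i},\qquad V=V_\xi:=\sum_iU_i,\qquad\eps:=\eps(\sep\mathbf e)\le\eps_0.
$$
We have $LU_i=-r_i^2f(U_i)$.

At each point of $\Sph$, all indices but at most one satisfy $x\cdot e_i\le\cos(\sep\mathbf e/2)$. For these indices, $U_i\le2\eps$ and $f(U_i)\le C\beta^2\eps$. Since $f$ is increasing and subadditive on $[0,\infty)$, the error
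$$
R:=LV+f(V)=f(V)-\sum_ir_i^2f(U_i)
$$
satisfies
\begin{equation}
\label{EqnError}
\|R\|_{L^\infty}\le\beta^C\big(\eps+\max_i|r_i-1|\big).
\end{equation}

The next lemma says that two flat cones repel each other.

\begin{lem}
\label{LemRepulsion}
For $\xi\in\mathcal Y$, we have
$$
J(V)\le\frac{N\beta\mu}{2}-\beta^{-C}\Big(\eps^2+\sum_i(r_i-1)^2\Big).
$$
If all $r_i=1$, then also $J(V)\ge N\beta\mu/2-\beta^C\eps^2$.
\end{lem}

\begin{proof}
A direct computation gives
$$
J(U_i)=\frac{\beta\mu}{2}\big[\beta r_i^{2\beta-2}-(\beta-1)r_i^{2\beta}\big]\le\frac{\beta\mu}{2}-c\beta^3\mu(r_i-1)^2,
$$
with equality when $r_i=1$. Using the equation for $U_i$, we find
$$
J(V)-\sum_iJ(U_i)=\frac{\beta^2}{2}\int G,
$$
where
$$
G:=V^\gamma-\sum_iU_i^\gamma-\Big(1-\frac1\beta\Big)\sum_{i\ne j}r_i^2U_i^{\gamma-1}U_j.
$$

We have $V^\gamma\ge\sum U_i^\gamma$ and $(x\cdot e_i)_+(x\cdot e_j)_+\le\cos^2(\sep\mathbf e/2)$ for $i\ne j$. Thus $G\ge-CN^2\eps^2$, which gives the lower bound.

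For the upper bound, put $\kappa=2/\beta=2-\gamma$, and $y_i=U_i/V$ where $V>0$. Then $\sum y_i=1$. We use the inequalities $(1-1/\beta)r_i^2\ge1-5\kappa/8$ and $y^{-\kappa}\ge1+\kappa(1-y)$ to get
\begin{align*}
V^{-\gamma}G&\le1-\sum_iy_i^{2-\kappa}-\Big(1-\frac{5\kappa}8\Big)\sum_iy_i^{1-\kappa}(1-y_i)\\
&\le-\kappa\Big(\frac38-\frac{5\kappa}8\Big)\sum_iy_i(1-y_i).
\end{align*}
Since $V\le3$, this gives $G\le-c\beta^{-1}\sum_{i\ne j}U_iU_j$. Finally, for a contact we have $U_iU_j\ge c\eps^2$ within distance $1/\beta$ of its midpoint.
\end{proof}

\subsection{The reduction}

Let $Z_\alpha=\partial V/\partial\xi_\alpha$ for $1\le\alpha\le Nd$. These functions span
$$
\mathcal Z_\xi:=\operatorname{span}\{[(x\cdot e_i)_+]^{\beta-1}x_k:\ 1\le i\le N,\ 1\le k\le d\}.
$$
In their Gram matrix, the $d\times d$ diagonal blocks are bounded below by $\beta^{-C}$. All other entries are bounded by $\beta^C\eps_0$. Hence
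\begin{equation}
\label{EqnGram}
\big(\langle Z_\alpha,Z_{\alpha'}\rangle\big)\ge\beta^{-C}.
\end{equation}
Here and below, inner products and orthogonality refer to $L^2(\Sph)$.

\begin{lem}
\label{LemCoercive}
Let $q:=f'(V+1/\beta)$. If $\phi\in H^1(\Sph)$ and $\phi\perp\mathcal Z_\xi$, then
$$
\int|\nabla\phi|^2+(q-\lambda)\phi^2\ge\beta\int\phi^2.
$$
\end{lem}

\begin{proof}
\textit{Step 1: One flat cone.}

Fix $e\in\Sph$. Put $\psi=[(x\cdot e)_+]^{\beta-1}$ and $x'=x-(x\cdot e)e$. For $\phi=\psi g$ with compact support in $\{x\cdot e>0\}$, we have
$$
Q_e(\phi):=\int|\nabla\phi|^2+\Big(\frac{(\beta-1)(\beta-2)}{(x\cdot e)^2}-\lambda\Big)\phi^2
=\int\psi^2\big(|\nabla g|^2-(2\beta+d-3)g^2\big).
$$
The operator $-\psi^{-2}\operatorname{div}(\psi^2\nabla\,\cdot\,)$ is diagonalized by the orthogonal polynomials in $x'$ for the weight $\psi^2$. Those of degree $k$ have eigenvalue $k(k+2\beta+d-4)$. Therefore
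\begin{equation}
\label{EqnModel}
Q_e(\phi)\ge2\beta\|\phi\|_{L^2}^2-5\beta\|P_e\phi\|_{L^2}^2,
\end{equation}
where $P_e$ is the projection onto the span of $\psi$ and the components of $\psi x'$.

\medskip
\textit{Step 2: Localization.}

Let $\ell=(\log\beta)^{1/4}$ and $r=\ell/\sqrt\beta$, so that $r=o(\theta_0)$. Denote by $\mathcal C_i(t)$ the open cap of radius $t$ around $e_i$. Choose cutoffs with $\sum_{i=0}^N\varphi_i^2=1$ and $\sum|\nabla\varphi_i|^2\le C/r^2=o(\beta)$. For $i\ge1$, we require that $\varphi_i=1$ on $\mathcal C_i(r)$ and that $\varphi_i$ is supported in $\mathcal C_i(2r)$.

On $\mathcal C_i(2r)$ we have $U_{e_i}\ge\beta^{-1/2}$, and so $V+1/\beta\le(1+o(1))U_{e_i}$. This gives
$$
q\ge(\beta-1)(\beta-2)(x\cdot e_i)^{-2}-o(\beta)\quad\text{on }\mathcal C_i(2r).
$$
Outside $\bigcup\mathcal C_i(r)$ we have $V+1/\beta\le3e^{-\ell^2/2}$, and so $q\ge\lambda+2\beta$ there.

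We now use the identity $\int|\nabla\phi|^2=\sum\int|\nabla(\varphi_i\phi)|^2-|\nabla\varphi_i|^2\phi^2$ together with \eqref{EqnModel}. The result is
\begin{equation}
\label{EqnIMS}
\int|\nabla\phi|^2+(q-\lambda)\phi^2\ge(2-o(1))\beta\|\phi\|_{L^2}^2-5\beta\sum_{i\ge1}\|P_{e_i}(\varphi_i\phi)\|_{L^2}^2.
\end{equation}

\medskip
\textit{Step 3: The projections.}

Take a unit vector in the range of $P_{e_i}$, and replace its term $\psi$ by $(x\cdot e_i)\psi$. This changes the vector by $o(1)$ in $L^2$, and produces some $Z\in\mathcal Z_\xi$. The $L^2$ norm of $Z$ is $o(1)$ outside $\mathcal C_i(r)$, and at most $\beta^C\eps_0$ outside $\mathcal C_i(\theta_0/2)$. Since $\langle\varphi_i\phi,Z\rangle=\langle(\varphi_i-1)\phi,Z\rangle$, we obtain
$$
\|P_{e_i}(\varphi_i\phi)\|_{L^2}\le o(1)\|\phi\|_{L^2(\mathcal C_i(\theta_0/2))}+\beta^C\eps_0\|\phi\|_{L^2}.
$$
The caps $\mathcal C_i(\theta_0/2)$ are disjoint. So the sum in \eqref{EqnIMS} is $o(1)\|\phi\|_{L^2}^2$.
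\end{proof}

\begin{lem}
\label{LemReduction}
For $\xi\in\mathcal Y$, the functional $\phi\mapsto J(V+\phi)$ has a unique minimizer $\phi_\xi$ in
$$
\mathcal A_\xi:=\{\phi\in H^1(\Sph):\ \phi\perp\mathcal Z_\xi,\ |\phi|\le1/\beta\}.
$$
The map $\xi\mapsto\phi_\xi$ is continuous into $H^1$. The function $v=V+\phi_\xi$ satisfies $Lv+f(v)\in\mathcal Z_\xi$, and
\begin{equation}
\label{EqnReduction}
\|\phi_\xi\|_{L^\infty}\le\beta^C\|R\|_{L^\infty}\le\frac1{2\beta},\qquad
J(V)-\beta^C\|R\|_{L^\infty}^2\le J(v)\le J(V).
\end{equation}
\end{lem}

\begin{proof}
Set $g(x,t)=f(V(x)+t)-f(V(x))$ for $|t|\le1/\beta$. Extend $g$ continuously to all $t$, with slope $q(x)$. Since $f'(t)$ is decreasing in $|t|$, we have $\partial_tg\ge q$. The concavity of $f$ on $[0,\infty)$ gives
\begin{equation}
\label{EqnGBound}
|g(x,t)|\le2\beta^2V^{-2/\beta}|t|\quad\text{where }V>0.
\end{equation}
Consider
$$
\widetilde J(\phi):=\int\Big(\frac{|\nabla\phi|^2-\lambda\phi^2}{2}+R\phi+\int_0^{\phi}g(x,t)\,dt\Big).
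$$
This equals $J(V+\phi)-J(V)$ whenever $|\phi|\le1/\beta$.

By Lemma \ref{LemCoercive}, $\widetilde J$ is strictly convex and coercive on $H^1\cap\mathcal Z_\xi^\perp$, and
$$
\widetilde J(\phi)\ge\tfrac\beta2\|\phi\|_{L^2}^2-\|R\|_{L^2}\|\phi\|_{L^2}.
$$
Its unique minimizer $\phi$ on this space therefore satisfies
$$
\|\phi\|_{L^2}\le C\|R\|_{L^\infty},\qquad-C\|R\|^2_{L^\infty}\le\widetilde J(\phi)\le0,
$$
and it solves
$$
L\phi+g(x,\phi)+R=Z\quad\text{for some }Z\in\mathcal Z_\xi.
$$

Test this equation with $Z_\alpha$. We have $|LZ_\alpha|\le\beta^C$, and $V^{-2/\beta}|Z_\alpha|\le C\beta$ in $\{V>0\}$. So \eqref{EqnGBound} and \eqref{EqnGram} give $\|Z\|_{L^\infty}\le\beta^C\|R\|_{L^\infty}$.

Since $tg(x,t)\ge0$, we have $-\Delta_\Sph|\phi|\le\lambda|\phi|+|Z-R|$. The local maximum principle on balls of radius $1/\beta$ yields $\|\phi\|_{L^\infty}\le\beta^C\|R\|_{L^\infty}$. By \eqref{EqnError} and \eqref{EqnHypothesis}, this is at most $1/(2\beta)$. Hence $\phi\in\mathcal A_\xi$, which proves all claims except continuity.

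For fixed $\beta$, the functions $\phi_\xi$ are bounded in $C^{1,1/2}$. If $\xi_k\to\xi$, then any limit of $\phi_{\xi_k}$ lies in $\mathcal A_\xi$ and solves the Euler-Lagrange equation at $\xi$. By strict convexity, it equals $\phi_\xi$.
\end{proof}

\subsection{Existence of cones}

\begin{proof}[Proof of Proposition \ref{PropExistence}]
Let $\bar\xi$ maximize the continuous function
$$
\Phi(\xi):=J(V_\xi+\phi_\xi)\quad\text{on }\mathcal Y.
$$
Write $\bar V$ and $\bar\phi$ for the corresponding functions, and set $v=\bar V+\bar\phi$.

\medskip
\textit{Step 1: The maximum is interior.}

Evaluate $\Phi$ at a point where all $r_i=1$ and $\sep\mathbf e=\theta_1$. By Lemma \ref{LemRepulsion}, \eqref{EqnError} and \eqref{EqnReduction},
\begin{equation}
\label{EqnLevel}
\frac{N\beta\mu}2-\beta^C\eps_1^2\le\Phi(\bar\xi)\le\frac{N\beta\mu}2-\beta^{-C}\Big(\eps^2+\sum_i(r_i-1)^2\Big),
\end{equation}
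where $\eps$ and $r_i$ refer to $\bar\xi$. Thus
\begin{equation}
\label{EqnInterior}
\eps+\max_i|r_i-1|\le\beta^C\eps_1<\eps_0.
\end{equation}
Since $\sep=\theta_0$ on $\partial\mathcal U$, the point $\bar\xi$ is interior to $\mathcal Y$.

\medskip
\textit{Step 2: The multipliers vanish.}

Write $Lv+f(v)=Z=\sum c_\alpha Z_\alpha(\bar\xi)$. For $\xi$ near $\bar\xi$, let $\phi'$ be the projection of $\phi_\xi$ onto $\mathcal Z_{\bar\xi}^\perp$. We have
\begin{equation}
\label{EqnProjection}
\langle Z_\alpha(\bar\xi),\phi_\xi\rangle=-\langle Z_\alpha(\xi)-Z_\alpha(\bar\xi),\phi_\xi\rangle.
\end{equation}
So $\phi_\xi-\phi'=O(|\xi-\bar\xi|)$ in $C^1$, and $\phi'\in\mathcal A_{\bar\xi}$ by \eqref{EqnReduction}. As $J$ is of class $C^1$ and $\phi_\xi\to\bar\phi$, we get
\begin{align*}
0\ge\Phi(\xi)-\Phi(\bar\xi)&\ge J(V_\xi+\phi_\xi)-J(\bar V+\phi')\\
&=\langle Z,V_\xi-\bar V+\phi_\xi\rangle+o(|\xi-\bar\xi|).
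\end{align*}
The direction of $\xi-\bar\xi$ is arbitrary. With \eqref{EqnProjection}, it follows that
$$
\sum_\alpha c_\alpha\big(\langle Z_\alpha,Z_{\alpha'}\rangle-\langle\partial_{\alpha'}Z_\alpha,\bar\phi\rangle\big)=0\quad\text{for all }\alpha'.
$$
The second matrix has norm at most $\beta^C\eps_0$. By \eqref{EqnGram}, all $c_\alpha$ vanish, and $v$ solves \eqref{EqnSphere}.

\medskip
\textit{Step 3: Conclusion.}

On $\{v<0\}$ we have $|v|\le1/\beta$, so that
$$
f(v)/v\ge\beta(\beta-1)\big(1+2\beta^{-1}\log\beta\big)>\lambda.
$$
Testing \eqref{EqnSphere} with the negative part of $v$ shows that $v\ge0$. Thus $v=w^\beta$ with $w\in\KGa$.

The first two terms in the desired estimate are bounded using \eqref{EqnInterior}, \eqref{EqnError} and \eqref{EqnReduction}. The third is bounded using \eqref{EqnLevel} and \eqref{EqnEnergy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCodes}]
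In case (1), let $\theta_1=\sep(E)$. Since $E$ is jammed, we can choose $\theta_0<\theta_1$ so that, in the component $\mathcal U$ of $\{\sep>\theta_0\}$ that contains $E$, the only maximizers of $\sep$ are the rotations of $E$.

In case (2), let $\theta_1$ be the optimal separation. Take $\theta_0=\theta_1/2$, and let $\mathcal U$ be a component that contains an optimal code.

In both cases, \eqref{EqnHypothesis} holds for large $\beta$. Proposition \ref{PropExistence} gives $w_\gamma$ and $\mathbf e^\gamma\in\mathcal U$, with $\Theta(w_\gamma)\to N$ and $\sep\mathbf e^\gamma\to\theta_1$. In particular, these cones are not flat.

Along any sequence $\gamma\to2$, we may assume that $\mathbf e^\gamma$ converges to a maximizer $\mathbf e$ of $\sep$ in $\mathcal U$. By Theorem \ref{ThmLimit}, we may also assume that $w_\gamma\to h_{E'}$ for some compact $E'\subset\Sph$.

The difference $w_\gamma^\beta-\sum U_{e_i^\gamma}$ is exponentially small in $\beta$. Hence $h_{E'}=1$ at each $e_i$, and $h_{E'}<1$ at all other points of $\Sph$. Therefore $E'=\{e_1,\dots,e_N\}$. This proves (2). It also proves (1), after we rotate each $w_\gamma$.
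\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMany}(1)]
By a volume comparison, the optimal separation of $N$ points satisfies $\theta_1\ge c_dN^{-1/(d-1)}$. If the constant $c$ in the theorem is small, then $\beta\theta_1^2\ge32M\log\beta$. With $\theta_0=\theta_1/2$, we have
$$
\eps(\theta_0)\le e^{-\beta\theta_1^2/32}\le\beta^{-M}\quad\text{and}\quad\eps(\theta_1)\le\eps(\theta_0)^2.
$$
So Proposition \ref{PropExistence} applies to a component that contains an optimal code.
\end{proof}

\section{Cones invariant under a group}
\label{SecGroup}

Under a symmetry constraint, a direct minimization gives cones for all $\gamma\in(1,2)$.

\begin{prop}
\label{PropGroup}
Let $G\subset O(d)$ be a closed subgroup, and let $\mathcal O\subset\Sph$ be an orbit of $G$. There is a $G$-invariant $w\in\KGa$ with
$$
\int w^{2\beta-2}\le\int[(h_{\mathcal O})_+]^{2\beta-2}.
$$
\end{prop}

\begin{proof}
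The function $H=\max_{e\in\mathcal O}U_e$ is a Lipschitz supremum of solutions. So it satisfies $LH+f(H)\le0$ in the sense of distributions. Testing with $H$ gives
\begin{equation}
\label{EqnTest}
\int\lambda H^2-|\nabla H|^2\ge\beta(\beta-1)\int H^\gamma.
\end{equation}

Let $K$ be the supremum of $\int\lambda\phi^2-|\nabla\phi|^2$ over $G$-invariant $\phi\in H^1$ with $\|\phi\|_{L^\gamma}=1$. By \eqref{EqnTest}, we have $K\ge\beta(\beta-1)\|H\|_{L^\gamma}^{\gamma-2}>0$.

The embedding $H^1\subset L^2$ is compact, so $\|\phi\|_{L^2}^2\le\eta\|\nabla\phi\|_{L^2}^2+C_\eta\|\phi\|_{L^\gamma}^2$ for every $\eta>0$. Hence $K$ is finite, and it is attained by some $\phi\ge0$. Averaging test functions over $G$ shows that $L\phi+K\phi^{\gamma-1}=0$.

Define $t>0$ by $Kt^{2-\gamma}=\beta(\beta-1)$. Then $v=t\phi$ solves \eqref{EqnSphere}, and $\|v\|_{L^\gamma}=t\le\|H\|_{L^\gamma}$.
\end{proof}

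\begin{proof}[Proof of Theorem \ref{ThmMany}(2)]
Apply Proposition \ref{PropGroup} to the group of signed permutations, with $\mathcal O$ the set of the $2d$ signed coordinate vectors. This gives a cone with $\Theta(w)\le2d$.

The set $\{w=0\}$ is a convex cone that is symmetric about the origin, so it is a subspace. It is invariant under an irreducible group, so it equals $\{0\}$. It remains to show that the radial cone has density larger than $2d$.

With $s=\beta-1$, the radial cone is $w=\sqrt{s/(s+d-1)}\,|x|$. Its density is
$$
T(s)=2\sqrt\pi\Big(\frac{s}{s+d-1}\Big)^s\frac{\Gamma(s+d/2)}{\Gamma(s+1/2)\,\Gamma(d/2)}.
$$
Put $y=(d-1)/s$. Since $(\log\Gamma)''(x)\ge1/x$, for $s\ge2$ we have
$$
(\log T)'(s)\ge\log\Big(1+\frac{2y}5\Big)-\log(1+y)+\frac y{1+y}.
$$
The right-hand side vanishes at $y=0$, increases for $y<2$, and then decreases to $1+\log(2/5)>0$. So $T$ is increasing on $[2,\infty)$.

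Our assumption on $\gamma$ means that $s\ge s_0:=\frac{10}3\log d-1$. By Stirling's formula,
$$
T(s_0)=(\sqrt2+o(1))(e/2)^{s_0}\quad\text{as }d\to\infty.
$$
Since $\frac{10}3(1-\log2)>1$, we have $T(s)\ge T(s_0)>2d$ for large $d$.
\end{proof}

We end with an example for the second alternative of Theorem \ref{ThmLimit}. Identify $\R^5$ with the space of traceless symmetric $3\times3$ matrices. The unit matrices with a double eigenvalue form a set $\mathcal V\subset\Sph$, the union of two antipodal Veronese surfaces. These surfaces are minimal in $\Sph$.

\begin{cor}
\label{CorVeronese}
There are minimizing cones in $\R^5$ with $w_\gamma\to h_{\mathcal V}$ as $\gamma\to2$.
\end{cor}

\begin{proof}
Let $G$ be generated by $x\mapsto-x$ and the conjugation action of $SO(3)$. Then $\mathcal V$ is an orbit of codimension $2$ in $\Sph$, and all other orbits have codimension $1$. Proposition \ref{PropGroup} gives $G$-invariant cones with
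$$
\int w_\gamma^{2\beta-2}\le C\beta^{-1}.
$$
These cones are even, so they are not flat. Let $h_E$ be a limit, as in Theorem \ref{ThmLimit}. The set $E$ is non-empty and $G$-invariant.

Suppose that $E$ contains a point outside $\mathcal V$. By Lemma \ref{LemPeak}, we have $w_\gamma^{2\beta-2}\ge c$ within distance $\beta^{-1/2}$ of an orbit that stays away from $\mathcal V$. This gives $\int w_\gamma^{2\beta-2}\ge c\beta^{-1/2}$, a contradiction. Hence $E=\mathcal V$.
\end{proof}

\begin{thebibliography}{BBLT}

\bibitem[AP]{AP} H. W. Alt, D. Phillips, \emph{A free boundary problem for semilinear elliptic equations}, J. Reine Angew. Math. 368 (1986).

\bibitem[Am]{Am} H. Amann, \emph{Saddle points and multiple solutions of differential equations}, Math. Z. 169 (1979).

\bibitem[AS]{AS} L. Ambrosio, H. M. Soner, \emph{A measure theoretic approach to higher codimension mean curvature flows}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997).

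\bibitem[An]{An} B. Andrews, \emph{Classification of limiting shapes for isotropic curve flows}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BBK]{BBK} Y. Baryshnikov, P. Bubenik, M. Kahle, \emph{Min-type Morse theory for configuration spaces of hard spheres}, Int. Math. Res. Not. (2014).

\bibitem[B]{B} L. Bonorino, \emph{Regularity of the free boundary for some elliptic and parabolic problems, I and II}, Comm. Partial Differential Equations 26 (2001).

\bibitem[BBLT]{BBLT} L. Bonorino, E. Brietzke, J. Lukaszczyk, C. Taschetto, \emph{Properties of the period function for some Hamiltonian systems and homogeneous solutions of a semilinear elliptic equation}, J. Differential Equations 214 (2005).

\bibitem[C]{C} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem[CT]{CT} M. Carducci, G. Tortone, \emph{Uniqueness of the blow-up for some Alt-Phillips cones}, arXiv:2606.17015.

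\bibitem[CJKT]{CJKT} H. Cohn, Y. Jiao, A. Kumar, S. Torquato, \emph{Rigidity of spherical codes}, Geom. Topol. 15 (2011).

\bibitem[DS]{DS} D. De Silva, O. Savin, \emph{Compactness estimates for minimizers of the Alt-Phillips functional of negative exponents}, arXiv:2211.00553.

\bibitem[F]{F} X. Fern\'andez-Real, \emph{Classification of blow-ups for the Alt-Phillips problem in three dimensions}, arXiv:2606.00538.

\bibitem[GW]{GW} C. Gui, J. Wei, \emph{Multiple interior peak solutions for some singularly perturbed Neumann problems}, J. Differential Equations 158 (1999).

\bibitem[LNW]{LNW} F.-H. Lin, W.-M. Ni, J. Wei, \emph{On the number of interior peak solutions for a singularly perturbed Neumann problem}, Comm. Pure Appl. Math. 60 (2007).

\bibitem[P]{P} D. Phillips, \emph{A minimization problem and the regularity of solutions in the presence of a free boundary}, Indiana Univ. Math. J. 32 (1983).

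\bibitem[SY1]{SY1} O. Savin, H. Yu, \emph{Stable and minimizing cones in the Alt-Phillips problem}, arXiv:2502.18192.

\bibitem[SY2]{SY2} O. Savin, H. Yu, \emph{Concentration of cones in the Alt-Phillips problem}, arXiv:2503.03626.

\bibitem[W]{W} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations 23 (1998).

\bibitem[WY]{WY} Y. Wu, H. Yu, \emph{On the fully nonlinear Alt-Phillips equation}, Int. Math. Res. Not. (2022).

\end{thebibliography}

\end{document}
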